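\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\grows}{\rightsquigarrow}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\defn}[1]{\textbf{#1}}

\title{Foliations forcing invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
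On closed 3-manifolds other than torus bundles, we determine which $C^2$ foliations force every transverse flow to have a proper closed invariant set. Each of the remaining foliations is transverse to a $C^\infty$ flow that is minimal and uniquely ergodic. We also show that every closed orientable hyperbolic 3-manifold with positive first Betti number carries such a flow, and that every closed orientable 3-manifold carries a uniquely ergodic $C^\infty$ flow without closed orbits. The flows are limits of Wilson plugs that are arranged to reproduce themselves under small perturbations.
\end{abstract}

\section{Introduction}

A foliation of a 3-manifold can leave its transverse flows little freedom. A flow transverse to a Reeb component has a closed orbit, and a flow transverse to a fibration of a hyperbolic 3-manifold has infinitely many. Buckminster and Rosevear \cite{BR} asked which foliations force closed orbits in this way, and they answered the question for $C^2$ finite depth foliations of atoroidal manifolds. When closed orbits are not forced, they remove them with $C^1$ plugs, which leave Denjoy minimal sets behind. We ask when nothing has to be left behind.

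\begin{question}\label{q:main}
Which foliations force every transverse flow to have a nonempty, proper, closed invariant set?
\end{question}

\subsection*{Results}
Let $M$ be a closed, connected, oriented 3-manifold and $\F$ a cooriented 2-dimensional foliation of $M$. A flow is \defn{minimal} if all of its orbits are dense, \defn{uniquely ergodic} if it has just one invariant probability measure, and \defn{strictly ergodic} if it is both. Our first theorem answers Question \ref{q:main} for $C^2$ foliations, with no assumption on depth.

\begin{mainthm}[Characterization Theorem]\label{thm:A}
Suppose that $\F$ is $C^2$ and that $M$ is not a torus bundle over the circle. The following are equivalent.
\begin{enumerate}
\item Some flow transverse to $\F$ is minimal.
\item Some $C^\infty$ flow transverse to $\F$ is strictly ergodic.
\item $\F$ has nontrivial holonomy, no compact leaf, and a minimal set all of whose complementary regions are products.
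\end{enumerate}
\end{mainthm}

Thus a $C^2$ foliation of $M$ forces an invariant set for one of three reasons: it has no holonomy, it has a compact leaf, or it has a minimal set with a nonproduct complementary region. Otherwise it does not even force a second invariant measure.

Finite depth foliations have compact leaves, so they do force invariant sets. On atoroidal manifolds the compact leaves can be removed, and our construction applies to the resulting $C^0$ foliations.

\begin{mainthm}\label{thm:B}
If $M$ is irreducible and atoroidal and $b_1(M)>0$, then $M$ carries a strictly ergodic $C^\infty$ flow. The Euler class of its normal bundle can be taken to have infinite order.
\end{mainthm}

By Agol's theorem \cite{Ag}, every closed hyperbolic 3-manifold has a finite cover to which this applies. Because of their Euler class, these flows are not tangent to any plane field.

Only one step of the construction needs a foliation. Leaving it out gives the following strong failure of the Seifert conjecture.

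\begin{mainthm}\label{thm:C}
Every nonsingular vector field on $M$ is homotopic to a $C^\infty$ vector field that is uniquely ergodic and has no closed orbit.
\end{mainthm}

We do not know whether a minimal flow on a 3-manifold must be transverse to some foliation, and we do not claim that our flows preserve a smooth volume.

\subsection*{Historical context and motivation}
\subsubsection*{Minimal flows}
The problem of deciding which manifolds carry minimal flows goes back to Gottschalk \cite{Go}. The classical smooth examples in dimension three are suspensions of minimal torus maps and horocycle flows of hyperbolic surfaces. The strong foliations of transitive Anosov flows give further examples \cite{Pl,BM}, some on hyperbolic manifolds \cite{FoH}. These generally have low regularity, and they are tangent to the weak foliations. We know of no published example of a $C^\infty$ minimal flow on a hyperbolic 3-manifold.

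\subsubsection*{Plugs and approximation by conjugation}
The plugs of Wilson \cite{Wi}, Schweitzer \cite{Sc} and Kuperberg \cite{Ku} destroy invariant sets, but each contains one of its own. The method of Anosov--Katok \cite{AK} and Fathi--Herman \cite{FH} produces strictly ergodic systems as limits of conjugates of periodic ones, but it needs a circle action. We run the second method with a Wilson plug in place of the circle action.

\subsection*{Proof techniques}
We consider flows in which a single Wilson plug traps every orbit. An arbitrarily small perturbation opens the plug, and the resulting map from entrance to exit can be prescribed freely. This is a version for flows of a theorem of Berger--Gourmelon--Helfter \cite{BGH}, and our proof adapts theirs.

We spend this freedom on building a new plug, which again traps every orbit and whose closed orbits visit a given open set. This is possible when the trapped region contains two copies of a tree of transverse discs and arcs that we call a \emph{skeleton}. A skeleton contains two spirals, along which the new plug is inserted. This comes from the idea in \cite{BR} of inserting plugs along curves of attracting holonomy. The spirals end between the two copies of the skeleton, in a variant of Kuperberg's self-insertion \cite{Ku}. The Baire category theorem then gives the flows.

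For minimality, a dense set of points must \emph{drain} into the spirals. This condition is related to Li's condition that a branched surface have no sink discs \cite{Li}. We obtain it from the foliation by choosing a spanning forest in each leaf, and by changing the forests one terminal vertex at a time, as Lov\'asz \cite{Lo} does for finite graphs.

\subsection*{Organization}
Section \ref{sec:background} fixes conventions and lists the results we quote. Section \ref{sec:plug} treats perturbations of the plug. Section \ref{sec:skeletons} shows how a skeleton is used to rebuild the plug, and Section \ref{sec:foliations} finds skeletons in foliations. The main theorems are proved in Section \ref{sec:flows}.

\section{Background}\label{sec:background}

\subsection{Foliations and flows}
Our foliations have smooth leaves and a continuous tangent plane field. This can always be arranged by an isotopy \cite{Ca}. A foliation is $C^2$ if in addition it has $C^2$ charts. Flows are generated by nonsingular, continuous, uniquely integrable vector fields, and ``smooth'' means $C^\infty$. We write $\T=\R/\Z$.

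A \defn{minimal set} of $\F$ is a nonempty closed union of leaves in which every leaf is dense. It is a compact leaf, all of $M$, or \defn{exceptional}. A component $U$ of its complement is a \defn{product} if some smooth transverse flow has no half-orbit contained in $U$. The orbits of that flow then fiber the metric completion of $U$ by intervals.

We use the following results. See \cite{CC} for general background.
\begin{itemize}
\item[(F1)] An exceptional minimal set of a $C^2$ foliation contains a leafwise loop whose holonomy has derivative different from $1$ \cite{Sa}. So does a $C^2$ foliation with dense leaves and nontrivial holonomy (Ghys; see \cite[\S1.2]{ET} or \cite{DK}).
\item[(F2)] A $C^2$ foliation without holonomy is $C^0$-approximated, as a plane field, by fibrations over the circle (Sacksteder, Tischler; see \cite[\S1.2]{ET}).
\item[(F3)] The leaves with trivial holonomy form a residual subset of any compact lamination \cite{EMT}.
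\item[(F4)] A homeomorphism of a closed surface with nonzero Euler characteristic has a periodic point \cite{Fu}.
\item[(F5)] If $M$ is irreducible and $b_1(M)>0$, then $M$ has a taut finite depth foliation \cite{Ga}.
\end{itemize}

\subsection{Height functions}
Fix a smooth nonsingular vector field $Y$ on $M$, with flow $\phi$. A \defn{flow box} is an embedding $S\times J\to M$ taking the intervals $\{x\}\times J$ to oriented orbit segments of $Y$. A diffeomorphism is \defn{vertical} if it is generated by a time-dependent multiple of $Y$. It then takes $Y$ to a positive multiple of $Y$.

A \defn{height function} for a compact set $K$ is a smooth function $f$, defined on an open neighborhood $Q$ of $K$, with $f|_K=0$ and $Yf>0$. We call $K$ \defn{transverse} if it has a height function. By a partition of unity, this holds as soon as $K$ is locally contained in surfaces transverse to $Y$. A smooth vector field $X$ on $M$ is \defn{$f$-admissible} if $Xf>0$ on $Q$ and $X$ is a positive multiple of $Y$ outside a compact subset of $Q$.

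\begin{lemma}\label{lem:normalize}
If $f$ and $f'$ are height functions for $K$, then $f'\circ V=f$ near $K$ for some vertical diffeomorphism $V$ that fixes $K$ pointwise and is supported near $K$.
\end{lemma}
\begin{proof}
Put $f_t=(1-t)f+tf'$. Integrate the field $\frac{f-f'}{Yf_t}\,Y$, which vanishes on $K$, after cutting it off away from $K$.
\end{proof}

\section{Perturbing a Wilson plug}\label{sec:plug}

\subsection{The plug}
Let $P=\T\times[-1,1]\times[-6,6]$, with coordinates $(\theta,y,z)$. A \defn{profile} is a smooth function $b(y,z)$ with values in $[0,1]$ that is even in $z$ and equals $1$ outside a compact subset of $\{|y|<1,\ 2<|z|<4\}$. It defines the vector field
\[
W_b=b\,\partial_z+\sgn(z)(1-b)\,\partial_\theta .
\]
We call $b$ a \defn{Wilson profile of width $r$} if its zero set is $[-r,r]\times\{\pm3\}$, it vanishes there to infinite order, and it does not depend on $y$ for $|y|\le r$. The closed orbits of $W_b$ are then the circles on which $b=0$. An orbit with $|y|\le r$ and $z\le 3$ is forward asymptotic to one of them. By symmetry, an orbit entering at $(\theta,y,-6)$ with $|y|>r$ exits at $(\theta,y,6)$. Set
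\[
Q_r=\{|y|<r,\ |z+3|<1\},\qquad R_r=\{|y|<r,\ |z|<2\}.
\]

For small $\delta$, let $\chi_\delta(y,z)$ be a product of cutoff functions in $y$ and $|z|$ that equals $1$ within distance $\delta$ of the zero set of $b$, vanishes beyond distance $3\delta$, and has derivatives bounded by powers of $1/\delta$. Since $b$ is flat along its zero set,
\begin{equation}\label{eq:flat}
(1-\chi_\delta)\,b\longrightarrow b\quad\text{in $C^\infty$ as }\delta\to0.
\end{equation}

\begin{lemma}[Opening Lemma]\label{lem:open}
Let $b$ be a Wilson profile of width $r$. Let $X'$ be a vector field on $P$ with $dz(X')>0$ that is a multiple of $\partial_z$ outside a compact subset of $Q_r$. Then there are vector fields $W_j\to W_b$ in $C^\infty$, equal to $\partial_z$ near $\partial P$, such that
\begin{enumerate}
\item $W_j$ is a positive multiple of $(\Phi_j)_*X'$, where $\Phi_j$ is a diffeomorphism of $P$ equal to the identity near $\partial P$ and on $R_r$;
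\item each orbit of $W_j$ crosses $P$, and spends equal times in $\{z<0\}$ and $\{z>0\}$.
\end{enumerate}
\end{lemma}

\subsection{Proof of the Opening Lemma}
Write $\mathbb A=\T\times(-r,r)$, and let $\rho_\omega$ be the rotation of $\mathbb A$ by $\omega$. Call a diffeomorphism $h$ of $\mathbb A$ \defn{cheap} if for every compact interval $J$, every $m$, and every $\eta>0$, there are
\begin{itemize}
\item a positive function $\beta$ on $J$, constant near each endpoint, and
\item a compactly supported family $(\xi_z)_{z\in \operatorname{int}J}$ of vector fields on $\mathbb A$ that integrates to $h$,
\end{itemize}
such that $\beta(z)$ and $\beta(z)\,(\rho_{\omega(z)})_*\xi_z$ have $C^m$ norm less than $\eta$ in all variables. Here $\omega'=1-1/\beta$; the constant of integration does not affect the norms.

\begin{lemma}\label{lem:cheap}
The end of any compactly supported isotopy of $\mathbb A$ starting at the identity is cheap.
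\end{lemma}
\begin{proof}
We follow the scheme of \cite{BGH}. Limits are taken in $C^\infty$, with supports in a fixed compact set.

(a) \emph{Products of cheap maps are cheap.} Use the outer thirds of $J$ for the two factors, and interpolate between the two small values of $\beta$ on the middle third.

(b) \emph{Limits of cheap maps are cheap.} Let $h_j\to h$ with $h_j$ cheap. On the last third of $J$, fix a small constant $\beta$. With $\beta$ fixed, any map close enough to the identity is generated there by a family $\xi_z$ obeying the required bound. Take $j$ so large that this applies to $hh_j^{-1}$, and use the first third for $h_j$.

(c) \emph{The flow of a compactly supported, rotation invariant field is cheap.} Take $\beta=1/N$ with $N$ large.

(d) \emph{If $\xi$ is such a field and $\sigma(\theta,y)=(\theta,y+u(\theta))$ with $u$ uniformly small, then $\sigma\exp(\xi)\sigma^{-1}$ is cheap.} Let $\chi(y)$ be compactly supported in $(-r,r)$ and equal to $1$ on an interval $[-r',r']$ over which $\operatorname{supp}\xi$ and its image under $\sigma$ lie. Let
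\begin{equation}\label{eq:contraction}
c_T=\exp(-T\chi y\,\partial_y),\qquad \sigma_T=c_T^{-1}\exp(e^{-T}u\chi\,\partial_y)\,c_T .
\end{equation}
Then $\sigma_T=\sigma$ on $\operatorname{supp}\xi$, so our map equals $\sigma_T\exp(\xi)\sigma_T^{-1}$. Generate its seven factors on seven equal parts of $J$, with $\beta=1/N$ and $T=\sqrt N$. The invariant factors contribute $O(N^{-1/2})$ to the norm, and the other two contribute $O(N^me^{-\sqrt N})$.

Let $\mathfrak g$ be the set of compactly supported fields whose flows are cheap at all times. By (a), (b) and the Trotter product formula, $\mathfrak g$ is a closed linear subspace. It is invariant under the flows of its own elements, so it is closed under brackets. Let $u(\theta)$ be arbitrary and let $v(y)$ have compact support. Apply (d) to $\xi=v\partial_y$ and to $su$, and differentiate at $s=0$. This gives $uv'\partial_y\in\mathfrak g$. Now choose compactly supported $v_0(y)$ and $v_1(y)$ with $v_0'=v_1=y$ near $\operatorname{supp}v$. Then
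\[
[uv_0'\partial_y,\,v\partial_y]=u\big((yv)'-2v\big)\partial_y,
\qquad
[uv\partial_y,\,v_1\partial_\theta]=uv\,\partial_\theta-u'yv\,\partial_y .
\]
The first identity gives $uv\partial_y\in\mathfrak g$, and the second then gives $uv\partial_\theta\in\mathfrak g$. By Fourier expansion in $\theta$, the space $\mathfrak g$ contains every compactly supported field. Finally, the end of an isotopy is a limit of products of autonomous flows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:open}]
Rescale $X'$ to the form $\partial_z+\xi'_z$, and let $h$ be the map of $\mathbb A$ generated by $\xi'_z$. Fix a small $\delta$. Choose $\beta$ and $\xi_z$ for $h$ on $J=[-3-\delta,-3]$ by Lemma \ref{lem:cheap}. Extend $\beta$ to a small, positive, even function of $z$ that equals a constant $\beta_0$ on $[-3+\delta/2,0]$. Put
\[
b'=(1-\chi_\delta)b+\chi_\delta\beta,\qquad
\omega(y,z)=\int_{-6}^z\sgn(s)\,\frac{1-b'(y,s)}{b'(y,s)}\,ds,
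\]
and $\Psi(\theta,y,z)=(\theta+\omega(y,z),y,z)$. The integrand is odd, so $\Psi$ is the identity near $\partial P$. On $R_r$ the function $\omega$ is a constant, which depends continuously on $\beta_0$ and tends to $-\infty$ as $\beta_0\to0$. We choose $\beta_0$ so that this constant is an integer. Define
\[
W=b'\,\Psi_*(\partial_z+\xi_z)=W_{b'}+\beta\,(\rho_\omega)_*\xi_z .
\]
By \eqref{eq:flat}, $W$ is as close to $W_b$ as we like, if we choose first $\delta$ and then $\eta$ small.

The isotopies $h_z$ and $h_z'$ generated by $\xi_z$ and $\xi_z'$ both end at $h$. Hence $\Theta(x,z)=(h_z(h'_z)^{-1}x,z)$ is supported in $Q_r$, and it takes $X'$ to $\partial_z+\xi_z$. This proves (1), with $\Phi=\Psi\Theta$. For (2), note that $dz(W)=b'$ is positive and even in $z$, and that $y$ varies along an orbit only where $b'$ does not depend on $y$.
\end{proof}

\section{Skeletons and rebuilding the plug}\label{sec:skeletons}

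\subsection{Overview}
If a plug traps a transverse set $K$, the Opening Lemma realizes every admissible change of the flow near $K$, up to conjugacy, by a small perturbation. In this section we find sets $K_k$ such that an admissible change near $K_k$ creates a new plug, which traps a copy of $K_{k+1}$. The result is Proposition \ref{prop:replug}.

\subsection{Growing transverse sets}
Fix a transverse compact set $K$. For transverse compact sets $C$ and $C'$ disjoint from $K$, we write $C\grows C'$ if the following holds. For any height functions $f$ for $K$ and $u$ for $C$, there is a diffeomorphism $F$ of $M$ such that
\begin{itemize}
\item $F_*Y$ is $f$-admissible, and
\item $f\circ F$ is a height function for $K$, and $u\circ F$ restricts to one for $C'$.
\end{itemize}
In particular, $F$ moves $C'$ into an arbitrarily small transverse surface around $C$. Such an $F$ takes $(f\circ F)$-admissible fields to $f$-admissible fields, so the relation $\grows$ is transitive. It holds whenever $C'\subset C$.

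\begin{lemma}[Pushing Lemma]\label{lem:push}
Let $K\sqcup C'$ be transverse and let $C\subset C'$ be compact. Let $B\times[0,1]\subset M$ be a flow box, where $B\subset\R^2$ is a compact convex set containing $0$. Suppose that
\begin{enumerate}
\item $B\times\{0,1\}\subset K$;
\item $K\cup C$ meets the box in finitely many sets $B_i\times\{t_i\}$, with each $B_i$ convex and containing $0$;
\item $C'$ is the union of $C$ and some of the levels $B\times\{t_i\}$ that meet $C$.
\end{enumerate}
Then $C\grows C'$.
\end{lemma}
\begin{proof}
Let $v$ be a height function for $K\cup C'$. By Lemma \ref{lem:normalize}, we may assume that $f=v$ near $K$ and $u=v$ near $C$. Extend the coordinates $(x,t)$ to a neighborhood of the box. By the same lemma, we may change them vertically so that $v=t-t_i$ near each piece of $K\cup C'$ in the box.

Let $r_\lambda$ be the flow of $-\chi(x)\,x\cdot\partial_x$, where $\chi\ge0$ equals $1$ near $B$ and is supported within distance $\delta$ of $B$. Let $\kappa(t)\geq 0$ equal $1$ on $[0,1]$ and be supported in $(-\delta,1+\delta)$. Set
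\[
F(x,t)=(r_{\lambda\kappa(t)}(x),t).
\]
For small $\delta$, the field $F_*Y$ is a positive multiple of $Y$ except near the top and bottom of the box. There $f$ equals $t$ up to a constant, so $F_*Y$ is admissible.

The points of $K\cup C$ in the support of $F$ lie on the levels $t_i$, in small neighborhoods of the sets $B_i$. Such neighborhoods can be taken convex, so $r_\lambda$ maps them into themselves for all $\lambda\ge0$. Thus $f\circ F$ vanishes on $K$ and $u\circ F$ vanishes on $C$. For large $\lambda$, the map $F$ also sends each added level into a small horizontal disc about $(0,t_i)\in C$, where $u$ vanishes.
\end{proof}

We call $0$ the \defn{center} of the box. A \defn{strip} for a closed set $N$ is a smooth embedding $\sigma\colon[0,1]^2\to M$ that takes vertical lines to oriented orbit segments and satisfies
\[
\sigma([0,1]\times\{0,1\})\subset N,\qquad \sigma((0,1]\times(0,1))\cap N=\varnothing .
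\]
Its \defn{initial} and \defn{final segments} are $\sigma(\{0\}\times(0,1))$ and $\sigma(\{1\}\times(0,1))$. The initial segment may meet $N$. A \defn{chain} is a finite sequence of strips in which each final segment is contained in the next initial segment.

Suppose that $p\notin K$ lies on the initial segment of a strip for $K$ and that $q$ lies on its final segment. After reparametrizing the strip so that $p$ and $q$ are on one level, Lemma \ref{lem:push} gives $\{p\}\grows\{q\}$. The same therefore holds for chains.

\subsection{Skeletons}
A \defn{cell} is the image of a compact convex subset of $\R^2$ under an embedding of a neighborhood transverse to $Y$. For instance, an embedded arc nowhere tangent to $Y$ is a cell. A \defn{tree} is a transverse set that is a finite union of cells, listed so that each one after the first meets the union of its predecessors in exactly one point.

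A \defn{spool} is a flow box $\T\times[-2,2]\times[-1,1]$. We write its points as $(t,y,z)$, with $t\in\R$ read modulo $1$. It contains the following sets:
\begin{align*}
\Sigma_k^\pm&=\{(t,y,\pm2^{-t}): 0\le t\le k,\ |y|\le1\} &&\text{(the spirals)},\\
\ell&=\{(0,y,0):1\le y\le2\}&&\text{(an arc ending at $o=(0,1,0)$)},\\
H&=\{(t,y,z):9\le t\le10,\ |y|\le1,\ |z|\le2^{-t}\}&&\text{(the region inside the tenth turn)},\\
\Gamma&=\{(t,y,z):0<t<9,\ |y|<1,\ 2^{-t-1}<|z|<2^{-t}\}&&\text{(the gaps between turns)}.
\end{align*}
Given a tree $Z$, a point outside $Z\cup H$ \defn{drains} if it lies on the first segment of a chain for $Z\cup H$ whose last segment lies in $\Gamma$.

\begin{definition}
A \defn{skeleton} for $Y$ is a tree $Z$ together with a spool, such that:
\begin{itemize}
\item[(S1)] $Z$ meets the spool in $\Sigma_{10}^+\cup\Sigma_{10}^-\cup\ell$. The spirals are the final parts of two rectangular cells. The first cell of $Z$ is an arc ending with $\ell$, and no other cell contains $o$.
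\item[(S2)] Every forward orbit of $Y$ meets $Z$.
\item[(S3)] The spool contains draining points with $y<-1$ and $y$ arbitrarily close to $-1$.
\end{itemize}
The skeleton is \defn{full} if the draining points are dense in $M\setminus H$.
\end{definition}

\begin{convention}
For the rest of this section we fix a skeleton, rescale $Y$ so that $Y=\partial_z$ near the spool, and let $k\ge10$ be an integer.
\end{convention}

Let $Z_k=Z\cup\Sigma_k^+\cup\Sigma_k^-$. This is again a tree. We call the two points $(k,1,\pm2^{-k})$ its \defn{tips}; they lie on the orbit through $o$. Fix a small $\eps>0$. Choose a smooth positive function $e$ on $Z_k$ that equals $\eps2^{-t}$ on the spirals, equals $1$ near $o$, is at most $1$ on $\ell$, and is at most $2\eps$ outside the spool. We take $e|_Z$ independent of $k$. Define
\[
Z_k(s)=\{\phi^{se(x)}(x):x\in Z_k\},\qquad s_k=2^{1-k}(1-\eps2^{1-k}),\qquad K_k=Z_k(s_k)\cup Z_k(-s_k).
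\]
The \defn{tube} is the union of the \defn{sheets} $Z_k(s)$ with $|s|\le s_k$. Its \defn{fiber} over $x\in Z_k$ is the orbit segment traced by $\phi^{se(x)}(x)$.

Consider the vertical segment of the spool through $o$. On it, the sheet $Z_k(s)$ has its \defn{root} at height $s$ and its tips at heights
\[
g_\pm(s)=2^{-k}(\pm1+\eps s)\in(-s_k,s_k).
\]
The earlier turns of its spirals pass at heights $|z|\ge2^{1-k}(1-\eps s_k)>s_k$. So for small $\eps$ the fibers of the tube are pairwise disjoint, with one exception: the fibers over the tips lie inside the fiber over $o$.

It follows that two sheets meet only when the root of one is a tip of the other. Near such a point both lie in a surface $\{z2^t=\text{const}\}$. Hence any finite union of sheets is transverse.

\begin{lemma}\label{lem:drain}
Take $K=K_k$. If $p$ drains and lies outside the tube, then $\{p\}\grows\{o\}$. If the skeleton is full, then $\{p\}\grows\{o\}$ for a dense set of $p\in M$.
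\end{lemma}
\begin{proof}
Let $\Omega=\{k-1<t<k,\ |y|<1,\ |z|<2^{-t}(1-\eps s_k)\}$ be the innermost chamber of $K_k$. A strip for $K_k$ leads from any point of $\Omega$ to $o$, which lies on its end wall $t=k$. The regions between consecutive spirals of $K_k$ are corridors. Following one in the direction of increasing $t$, we arrive at a segment of the starting wall $t=k-1$ of $\Omega$, and one more strip leads into $\Omega$. From a point interior to a fiber over $x\ne o$, follow a piecewise smooth path in $Z_k\setminus\{o\}$ to a spiral. The fibers over this path form a chain for $K_k$ that ends in a corridor. So $\{p\}\grows\{o\}$ for a dense subset of the union of $H$ and the tube.

Now let $p$ drain and lie outside the tube. The set $Z_k\setminus Z$ is contained in $H$, and so are the fibers over the tips. Hence the tube meets each noninitial segment of a strip for $Z\cup H$ only in the two half-fibers at its ends. Removing the half-fibers at the ends of all segments turns a chain for $Z\cup H$ into a chain for $K_k$. This chain leads from $p$ to a corridor.
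\end{proof}

\begin{lemma}[Reproduction]\label{lem:reproduce}
Take $K=K_k$. Then $\{o\}\grows K_{k+1}$.
\end{lemma}
\begin{proof}
We first grow the five sheets $Z_k(s)$ for
\[
s=0,\qquad s=\pm2^{-k}=g_\pm(0),\qquad s=\pm s_{k+1}=g_\pm(\mp2^{-k}),
\]
in this order. They are disjoint from $K_k$. The root of the first is $o$, and the root of each later one is a tip of a sheet that is already complete.

We grow a sheet one cell at a time, in the order given by the tree. For a cell $B$, apply Lemma \ref{lem:push} to the part of the tube over $B$. This is embedded, since no cell contains both $o$ and a tip. Its center is the point where $B$ is attached, or $o$ if $B$ is the first cell. The set $K_k$ and the complete sheets meet this box in entire levels, and the current sheet meets it in one point over the center. There are only two other possible intersections.
\begin{itemize}
\item If $B$ is the first cell, the box contains tips of sheets. These lie over the center.
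\item If $B$ contains a tip, the box may contain roots. These lie on complete sheets, because the roots at heights $0$ and $\pm s_k$ are not in the fibers over the tips.
\end{itemize}
So the lemma applies at each step.

Now discard everything except $Z_k(\pm s_{k+1})$. It remains to extend its four spirals by one turn. Apply Lemma \ref{lem:push} to the boxes
\[
\{t\in I,\ |y|\le1,\ |z|\le2^{1-t}(1-\eps s_k)\},\qquad I=[k,k+\tfrac12],\quad\text{then}\quad I=[k+\tfrac12,k+1],
\]
with levels $\{z2^t=\text{const}\}$ and center $(t,y)=(\min I,1)$. Their tops and bottoms lie in $K_k$. Apart from these, the first box meets our sets only in the ends of spirals, on the wall $t=k$, and in roots, which lie over the center. The second meets them only in the ends of spirals on the wall $t=k+\frac12$. Indeed it misses the roots, because $s_k>2^{-k}$ implies $s_{k+1}>2^{-k}(1-\eps s_k)$. The resulting set is $K_{k+1}$.
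\end{proof}

\subsection{Rebuilding the plug}
Let $\iota\colon P\to M$ be a flow box and $b$ a Wilson profile of width $r$. Suppose that
\[
K_k\subset\iota(\{|y|<r,\ z=-3\})\quad\text{for some }k\ge10.
\]
A smooth vector field is \defn{plugged} if, for some such $\iota$ and $b$, it is a positive multiple of $\iota_*W_b$ on $\iota(P)$ and of $Y$ elsewhere. Let $\PP$ be the set of images of plugged fields under diffeomorphisms of $M$.

Until it is trapped, an orbit of a plugged field follows a single orbit of $Y$ outside $\iota(P)$. By (S2) that orbit meets $K_k$. Therefore \emph{every orbit of a field in $\PP$ is forward asymptotic to a closed orbit of its plug}.

\begin{proposition}\label{prop:replug}
For every height function $f$ for $K_k$, the set $\PP$ contains an $f$-admissible field. If the skeleton is full and $U\subset M$ is open and nonempty, this field can be chosen so that all of its closed orbits meet $U$.
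\end{proposition}
\begin{proof}
\emph{Step 1: moving $U$.} If the skeleton is full, Lemmas \ref{lem:drain} and \ref{lem:reproduce} give a point $p\in U$ with $\{p\}\grows K_{k+1}$. Take a height function for $p$ whose domain lies in $U$, and let $F$ be the resulting diffeomorphism. Replacing $f$ and $U$ by $f\circ F$ and $F^{-1}(U)$, we may assume that $K_{k+1}\subset U$. If the skeleton is not full, take $U=M$. By Lemma \ref{lem:normalize}, we may also assume that $f$ is locally a function of $z2^t$ near the edges $y=-1$ of the spirals of $K_k$.

\emph{Step 2: an admissible plug.} Choose a draining point $(t_1,y_1,z_1)$ as in (S3). Every point of the spool over $(t_1,y_1)$ then drains. Let $c=1+\eps s_k$, so that the spirals $z=\pm c2^{-t}$ belong to $K_k$. Write $(\theta,\eta,\zeta)$ for the coordinates on $P$, and define a flow box by
\[
\iota(\theta,\eta,\zeta)=(\theta,\ y_1+\delta\eta,\ z(\zeta)),
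\]
where $z(\zeta)$ is odd, has positive derivative, and equals $c2^{\zeta-7}$ for $\zeta\ge\frac12$. For small $\delta$, the box $\iota(P)$ is disjoint from $K_k$. On $\{\zeta\le-\frac12\}$ put $\varphi=\zeta-\theta\in\T$. The level sets of $\varphi$ are sideways extensions of spirals, and $\{\varphi=0\}$ extends a spiral of $K_k$. We take $y_1$ so close to $-1$ that $f$ is a function of $\varphi$ near $\{\varphi=0\}$, and that a level set extending a spiral of $K_{k+1}$ lies in $U$. We require the same of the mirror images in $\{\zeta\ge\frac12\}$.

Fix a Wilson profile $b$. In the coordinates $\varphi$ and $x=(\eta,\zeta)$, the field $Y$ is parallel to $\partial_\varphi+\partial_\zeta$, and $W_b=\partial_\varphi+b\,\partial_\zeta$. Let $\tau_s$ and $w_s$ be the flows of $\partial_\zeta$ and $b\,\partial_\zeta$. Choose a smooth function $\lambda$ with $\lambda(\varphi+1)=\lambda(\varphi)+1$ and $|\lambda(\varphi)-\varphi|\le1$ that is locally constant outside a small neighborhood of $\Z$. The formula
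\[
G(\varphi,x)=\big(\varphi,\ \tau_{\varphi-\lambda(\varphi)}\,w_{\lambda(\varphi)-\varphi}(x)\big)
\]
defines a diffeomorphism supported in $\{|\eta|<1,\ -5<\zeta<-1\}$. It takes the orbit $(\varphi,w_\varphi x)$ of $W_b$ to the curve $(\varphi,\tau_{\varphi-\lambda}w_\lambda x)$, which is an orbit of $Y$ wherever $\lambda'=0$. Extend $G$ to $\{\zeta>0\}$ by reflection.

Then $G_*W_b$ is parallel to $Y$ except near $\{\varphi=0\}$ and its mirror image, where $f$ increases along it. So it is admissible. Each of its lower closed orbits crosses every level set of $\varphi$, and so meets $U$. The same holds for the upper ones.

\emph{Step 3: making it trap everything.} The point $p=\iota(t_1,0,-3)$ drains, so $\{p\}\grows K_{k+1}$. Apply this with $u=\zeta+3$ on $\iota(Q_r)$, and with $f$ restricted to a neighborhood of $K_k$ that misses $\iota(P)$. Let $F$ be the resulting diffeomorphism. Let $X$ equal $F_*Y$ outside $\iota(P)$ and a positive multiple of $\iota_*W_b$ inside. The map $F^{-1}\iota$ is a flow box for $Y$, and $K_{k+1}$ lies in its level $\{|\eta|<r,\ \zeta=-3\}$. Hence $F^{-1}_*X$ is plugged and $X\in\PP$. The field $G_*X$ has the required properties.
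\end{proof}

\section{Skeletons in foliations}\label{sec:foliations}

\begin{convention}\label{conv:foliation}
In this section, $\Lambda$ is a minimal set of $\F$, and $Y$ is a smooth transverse field all of whose half-orbits meet $\Lambda$. We are given a leaf $L_0\subset\Lambda$ on which $\Lambda$ accumulates from both sides. It contains a simple closed curve $c$ with two-sided attracting holonomy, and $c$ does not bound a compact subsurface of $L_0$. We do not assume that $\F$ is $C^2$.
\end{convention}

\subsection{Overview}
Our goal is the following.

\begin{proposition}\label{prop:skeleton}
The field $Y$ has a full skeleton contained in $L_0$.
\end{proposition}

We cut $M$ into prisms, and in each leaf we choose routes from every triangle to a spool around $c$. A horizontal cell is needed wherever the routes change discontinuously. The main point is to make these cells disjoint triangles, so that they can be joined into a tree.

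If $\Lambda\ne M$, we count each complementary region, together with its two boundary leaves, as a single leaf. Accordingly, the \defn{heights} on an orbit segment are the points of the interval obtained by collapsing each closed gap of $\Lambda$. Holonomy acts on heights, and in this sense every leaf is dense.

\subsection{Prisms and tiles}
Let $A=\T\times[-1,1]$ be an annular neighborhood of $c$ in $L_0$. Each component of $L_0\setminus A$ is unbounded in $L_0$. Its limit set is therefore a nonempty closed union of leaves, and so equals $\Lambda$. Fix one component $L'$.

The leaves passing just above or below $A$ contain half-infinite strips that spiral onto $A$. Choose such strips $\Sigma^+,\Sigma^-\subset L'$, one on each side, starting over $\{0\}\times[-1,1]$. Let $V$ be the compact region between their first turns. The \defn{mouth} is the vertical rectangle in $\partial V$ strictly between the beginning and the end of the first turn of $\Sigma^+$.

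Every half-orbit crosses $L'\setminus V$. By compactness, there are finitely many small closed discs $E_j\subset L'\setminus V$ whose interiors meet every half-orbit. Each disc can be moved to infinitely many nearby plaques of $L'$. So we may take the discs disjoint and, after doubling the collection, assume that each closed orbit meets their interiors at least twice. Put their boundaries in general position, under projection along orbit segments of bounded length, with each other and with the vertical boundary of $V$.

The maximal orbit segments in the complement of $V\cup\bigcup E_j$ are now parametrized by finitely many compact surfaces with corners, glued along edges. Triangulate this complex finely and smoothly, and subdivide it barycentrically twice. This cuts $M\setminus\operatorname{int}V$ into finitely many embedded \defn{prisms}. Each is a flow box over a triangle, with top and bottom in the discs or in $\Sigma^\pm$. Let $\J$ be the disjoint union of their intervals of heights. A \defn{tile} is a point of $\J$, or the leafwise triangle that it represents.

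For each leaf $L$, the closure $L^*$ of $L\setminus(V\cup\bigcup E_j)$ is triangulated by tiles in the interior of $\J$. Apart from $A$, we have removed from $L$ a locally finite disjoint family of discs and half-infinite strips, each with connected boundary. So $L^*$ is connected if $L\ne L_0$, and the components of $L_0^*$ correspond to those of $L_0\setminus A$. By density, each component has infinitely many tiles and has an edge in the mouth. Because of the subdivision, it stays connected when one tile is deleted.

\subsection{Drainage}
An edge of a tile $t$ is an \defn{exit} if holonomy across it takes a neighborhood of $t$ in $\J$ into the mouth or into one interval of $\J$. The edges interior to $L^*$ and the edges in the mouth are exits. From the top or bottom of a prism, one can walk through exits along the disc or spiral containing it, and then step off its boundary into $L_0^*$. So from every tile, some sequence of exits leads to the mouth.

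A \defn{drainage} assigns to each tile an exit, called its \defn{door}, subject to two conditions.
\begin{itemize}
\item The door is locally constant on $\J$, except at finitely many interior points, the \defn{jumps}. At a jump both one-sided limits are exits, and we count both as doors.
\item Following doors always leads to the mouth in a bounded number of steps.
\end{itemize}
A jump is \defn{simple} if no door leads into it.

\begin{lemma}\label{lem:drainage}
There is a drainage with the following properties.
\begin{enumerate}
\item For each circle of $\partial A$, exactly one edge of $L_0^*$ leaving that circle is not a door.
\item The jumps are simple. They are pairwise disjoint triangles in $L'$, and they miss $A$, $\Sigma^\pm$ and the discs $E_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: a first drainage.} The tiles of $L_0^*$ that touch a circle of $\partial A$ form an annulus. Choose a route through exits that visits each of them once, going around the annulus, and then continues to the mouth outside both annuli without repeating a tile. Do this for both circles, and let the second route merge with the first if they meet. Choose a route from every other tile as well.

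Working backward along a route, choose for each tile a compact interval neighborhood in $\J$ that its exit takes into the mouth or into the relative interior of the interval chosen just before. By compactness we obtain a finite list $I_1,\dots,I_q$ of intervals whose relative interiors cover $\J$. Each has an exit that takes it into the mouth or into the relative interior of an earlier interval. We put first on the list pairwise disjoint intervals for the two special routes. By (F3), we may arrange that the endpoints not in $\partial\J$ lie in distinct leaves, that these leaves have trivial holonomy on heights, and that none of them is $L_0$ or a complementary region.

Give each tile the exit of the first interval containing it. The jumps are among the endpoints. Passing through a door, including either door at a jump, lowers the least index $i$ for which the tile is in the relative interior of $I_i$. So this is a drainage, and it satisfies (1).

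\emph{Step 2: decomposing a jump.} Let $L$ be the leaf of a jump $t$. Call a choice of one exit for each tile of $L^*$ a \defn{forest} if every tile is led to the mouth and has only finitely many tiles upstream. A \defn{switch} passes from one forest to another by changing the exit of one tile. It is \defn{simple} if that tile has no other tile upstream. The two doors at $t$ define a switch.

We claim that every switch is a finite composition of simple ones. Let $D$ be the finite set consisting of the switched tile $t$ and the tiles upstream of it, and use induction on $|D|$. Suppose that $D\ne\{t\}$. Since $L^*$ is infinite and stays connected when $t$ is deleted, some tile $t'\in D\setminus\{t\}$ is adjacent to a tile outside $D$. Redirect $t'$ to that tile, then switch $t$, and then restore the exit of $t'$. Each of these is a switch, because the new exit of $t$ leads out of $D$. In each, the switched tile and the tiles upstream of it number fewer than $|D|$. This proves the claim.

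\emph{Step 3: spreading the switches out.} Take a compact connected part of $L$ containing the tiles switched in Step 2, their neighbors, and the routes from all of these in each intermediate forest. Since $L$ has trivial holonomy, this part has a neighborhood made of parallel copies, indexed by an interval of heights. Make the neighborhood so thin that the doors in it vary only at the given jump. Make it also miss $A\cup\Sigma^\pm$, the discs, the special routes, and the neighborhoods chosen for the other jumps.

The copies that lie in $L'$ are dense. Choose one of them for each simple switch, in increasing order, and use the intermediate forests at the heights in between. A route that meets an altered tile now follows one of these forests to the mouth. Doing this at every jump gives a drainage satisfying (1) and (2).
\end{proof}

\subsection{Building the tree}
\begin{proof}[Proof of Proposition \ref{prop:skeleton}]
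Take the drainage of Lemma \ref{lem:drainage}, and work in the component of $L_0^*$ corresponding to $L'$. Call an edge \defn{free} if it is not the door of a tile other than a jump. Any two vertices are joined by a path of free edges. Indeed, a door can be bypassed along the other two edges of its tile. If one of these is again a door, it belongs to a tile upstream, so the process terminates.

By Lemma \ref{lem:drainage}(1), only one free edge leaves each circle of $\partial A$. So a simple free path between vertices not on $\partial A$ avoids $\partial A$. Let $e_0$ be the free edge leaving a circle of $\partial A$ adjacent to $L'$, and let $o$ be its endpoint on that circle.

Call the discs $E_j$, the jumps, and the strips $\Sigma^\pm$ the \defn{pieces}. They are pairwise disjoint. Starting from $e_0$, repeatedly add a shortest free path to a piece not yet included, together with that piece. Once all pieces are included, cut off $\Sigma^\pm$ along the arc of $A$ through $o$, after many more turns. The result is a tree $Z\subset L_0$. Near $A$, it consists only of the two spirals and an end of $e_0$. So if enough turns are kept, a slightly wider annulus and a suitable vertical coordinate give a spool satisfying (S1). Condition (S2) holds because $Z$ contains the discs.

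It remains to show that a dense subset of $M\setminus H$ drains, which also gives (S3). A point between two turns of $\Sigma^\pm$ and outside $H$ drains by following the spirals. Next, cut the prisms along the jumps into \defn{slices}. The top and bottom of a slice lie in $Z$, its interior misses $Z$, and its interior tiles all have the same door. Consider the open vertical segment of the slice over the midpoint of this door.
\begin{itemize}
\item It misses the discs and spirals, since the door is an exit.
\item It misses the jumps, since they are simple.
\item It misses the added edges, since they are free.
\end{itemize}
So it is the final segment of a strip starting at any interior point of the slice, or on the segment over the midpoint of another of its edges. Since the jumps are simple, it is contained in the side of a single further slice, or in the mouth. Following doors thus gives a chain from any interior point of a slice to the mouth, and from there along $\Sigma^+$ to $\Gamma$.
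\end{proof}

\section{Constructing strictly ergodic flows}\label{sec:flows}

\subsection{The category argument}
Let $\overline\PP$ be the closure of $\PP$ in the space of nonsingular vector fields with the $C^\infty$ topology. It is a Baire space, and it is nonempty by Proposition \ref{prop:replug}.

\begin{theorem}\label{thm:generic}
If $Y$ has a skeleton, then a residual set of fields in $\overline\PP$ are uniquely ergodic and have no closed orbit. If the skeleton is full, then a residual set are strictly ergodic.
\end{theorem}
\begin{proof}
Each of the following conditions is open:
\begin{itemize}
\item[(i)] there is no closed orbit of period at most $T$;
\item[(ii)] every orbit meets a given nonempty open set $U$;
\item[(iii)] the integrals of a given continuous function against invariant probability measures differ by less than a given positive number.
\end{itemize}
Countably many such conditions imply the theorem. Since $\PP$ is invariant under diffeomorphisms, it suffices to approximate each plugged field $X$ by fields in $\PP$ satisfying any one of them.

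Identify the plug of $X$ with $P$, so that $X=a\,W_b$ there, with $a>0$. The function $f=z+3$ on $Q_r$ is a height function for $K_k$. Let $X'\in\PP$ be $f$-admissible, as in Proposition \ref{prop:replug}, and apply Lemma \ref{lem:open} to it. Let $X_j$ equal $aW_j$ on $P$ and $X$ elsewhere. Then $X_j\in\PP$ and $X_j\to X$.

(i) Closed orbits of $X_j$ with bounded period would accumulate on a closed orbit of $X$. They would then lie in $P$, which every orbit of $W_j$ crosses. So (i) holds for large $j$.

(ii) Here we assume that the skeleton is full. A dense set of points have $X$-orbits that meet $R_r\cup(M\setminus P)$. So there is a small open set $U'\subset R_r\cup(M\setminus P)$ whose closure is carried into $U$ by the flow of $X$ at some time. The same is then true for $X_j$ when $j$ is large. Choose $X'$ so that its closed orbits meet $U'$. Then all orbits of $X'$ meet $U'$. Since $\Phi_j$ is the identity on $U'$, all orbits of $X_j$ meet $U'$, and therefore $U$.

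(iii) Call a measure $\mu$ \defn{balanced} if $\int_P a\sgn(z)\,d\mu=0$. By Lemma \ref{lem:open}(2), all invariant measures of $X_j$ are balanced. Their limits are $X$-invariant, and so are carried by the closed orbits of $X$. The integrand is continuous there, so the limits are balanced as well. Exactly one balanced invariant probability measure $\mu_0$ is carried by the two circles $\{y=0,\ z=\pm3\}$.

We now squeeze the closed orbits toward these circles. Choose $r'<r$ with $K_k\subset\{|y|<r'\}$, and a Wilson profile $b_1$ of width $r'$. Then
\[
b'=(1-\chi_\delta)b+\eta\chi_\delta b_1
\]
is a Wilson profile of width $r'$. With $c_T$ as in \eqref{eq:contraction}, let $G(x,z)=(c_{T\kappa(z)}(x),z)$, where $\kappa$ is even, is supported within $\delta$ of $\pm3$, and equals $1$ at $\pm3$. On the support of $G$ we have $b'=\eta b_1$, and $G$ preserves $\partial_\theta$. So $G_*W_{b'}-W_{b'}\to0$ as $\eta\to0$, for fixed $T$ and $\delta$.

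Replacing $W_b$ by $G_*W_{b'}$ therefore gives fields $X^{(T)}\in\PP$ that converge to $X$ as $T\to\infty$, and whose closed orbits lie in $\{|y|\le e^{-T},\ z=\pm3\}$. Approximate each $X^{(T)}$ as above. The invariant measures of the approximating fields are still balanced, since $G$ preserves $z$. A diagonal sequence gives fields in $\PP$ that converge to $X$ and whose invariant probability measures all converge to $\mu_0$. These eventually satisfy (iii).
\end{proof}

An admissible field is homotopic to $Y$ by linear interpolation. So the fields given by Theorem \ref{thm:generic} can be taken homotopic to $Y$.

\subsection{Proof of the Characterization Theorem}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Clearly (2) implies (1).

\emph{(1) implies (3).} Let $X$ be a transverse minimal flow. If $\F$ has a compact leaf, that leaf is a global cross-section of $X$. If $\F$ has no holonomy, then $X$ has a global cross-section by (F2). In either case the return map has no periodic point. By (F4), $M$ would be a torus bundle, which we have excluded.

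Now let $\Lambda$ be any minimal set of $\F$. Every orbit segment of $X$ of some fixed length crosses a given open disc in a leaf of $\Lambda$. The same holds for a smooth field close to $X$, so the complementary regions of $\Lambda$ are products.

\emph{(3) implies (2).} Let $\Lambda$ be the given minimal set. We first verify Convention \ref{conv:foliation}.

Any smooth transverse field crosses all but finitely many complementary regions, since the others are thin \cite[\S5.2]{CC}. So finitely many fields $Y_i$ suffice to show that all regions are products. Outside compact parts of the completions of finitely many regions, the complement of $\Lambda$ is so thin that every convex combination of the $Y_i$ crosses it. These compact parts are disjoint, since $\Lambda$ has no isolated leaf. Patching the $Y_i$ by a partition of unity gives one field $Y$ whose half-orbits all meet $\Lambda$.

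By (F1), some holonomy map $g$ of a transversal interval $I$ is a uniform contraction with a fixed point $x\in\Lambda$. Choose points $x_1<x_2<x_3$ of $I$ on the leaf through $x$, and a holonomy map $h$ with $h(x)=x_2$. For large $n$, the map $hg^n$ uniformly contracts $I$ into $(x_1,x_3)$. Its fixed point is the limit of the iterates of both $x_1$ and $x_3$. So $\Lambda$ accumulates from both sides on the leaf $L_0$ through this point. The logarithm of the derivative of holonomy is a nonzero homomorphism on $H_1(L_0)$, so it is negative on some simple closed curve $c$. This curve is attracting and does not bound.

By Proposition \ref{prop:skeleton} there is a full skeleton $Z\subset L_0$. Transversality is an open condition. So by Theorem \ref{thm:generic}, it suffices to find one field in $\PP$ that is transverse to $\F$.

Since $Z$ is simply connected, it lifts along $Y$ to the leaf through any point just above or below $o$. Fix a leafwise spiral strictly between the turns of $\Sigma^+$, and let $o_+$ be its point over $o$ between the passes $t=k-1$ and $t=k$ of $\Sigma^+$. Define $o_-$ in the same way from $\Sigma^-$. As $k\to\infty$, the lifts of $Z$ through $o_\pm$ converge to $Z$. Extend their spirals along the leaves to $t=k$, and call their union $K'$. For large $k$, both $K'$ and $K_k$ are obtained from two copies of $Z_k$ by moving points along orbits, and corresponding points occur in the same order along each orbit. Linear interpolation of the displacements is then an isotopy. It extends to a vertical diffeomorphism taking $K_k$ to $K'$.

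Let $S$ be a leafwise neighborhood of $K'$, and let $f$ be the time coordinate on a flow box $S\times(-2\delta,2\delta)$. Proposition \ref{prop:replug}, transported to $K'$, gives a field $X\in\PP$ that is a multiple of $Y$ outside this box and of $\partial_f+\xi$ inside it. Here $\xi$ is horizontal and compactly supported in $S\times(-\delta,\delta)$. Apply a vertical diffeomorphism, supported in the box, that is given by $f\mapsto\delta e^{N(f-\delta)}$ near the support of $\xi$. On the image of that support, we have $f>0$ and the field is a multiple of $Nf\,\partial_f+\tilde\xi$, with $\tilde\xi$ horizontal and bounded independently of $N$.

The foliation is defined by a $C^1$ form $\alpha$ with $\alpha(Y)=1$. It vanishes on horizontal vectors along $f=0$, so $|\alpha(\tilde\xi)|\le Cf$ for a constant $C$. For $N>C$, the new field is transverse to $\F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
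We remove the compact leaves of a finite depth foliation. Similar modifications of holonomy appear in \cite{Ts,Me,Zu}.

\begin{lemma}\label{lem:minimalize}
If $M$ is as in Theorem \ref{thm:B}, then it has a foliation with all leaves dense and with a nonseparating curve of two-sided attracting holonomy. Its Euler class has infinite order.
\end{lemma}
\begin{proof}
Start with a foliation given by (F5). Its compact leaves have genus at least two. We may assume that their union consists of finitely many disjoint, trivially foliated products $\Sigma\times[0,1]$. Indeed, if $M$ fibers, we can take the fibration sheared along one nonseparating annulus. If not, the compact leaves lie in finitely many disjoint, possibly degenerate, product regions bounded by compact leaves \cite[Chapter 6]{CC}. We thicken the degenerate ones and foliate all of them trivially.

Fix one product, and parametrize a transversal by $(-\eta,1+\eta)$. There are no compact leaves just above $\Sigma\times\{1\}$, so all leaves passing there accumulate on it. One of least depth meets the transversal in a monotone sequence converging to $1$. Holonomy shifts this sequence, which defines a nonzero \defn{juncture class} $j_+\in H^1(\Sigma;\Z)$. A loop with $j_+\ne0$ has no fixed points just above $1$. Define $j_-$ below $0$ in the same way. Choose disjoint punctured tori $T_\pm\subset\Sigma$ with $j_\pm|_{T_\pm}\ne0$. We change the holonomy over $T_\pm$, keeping it fixed along $\partial T_\pm$ and near the ends of the transversal.

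Let $a$ and $b$ be the holonomy maps of a basis of $\pi_1T_+$, chosen so that $a(x)<x$ for $x>1$. The same inequality holds for $\bar a=bab^{-1}$, and the holonomy of $\partial T_+$ is $a^{-1}\bar a$. Let $s$ be a homeomorphism with $s(x)<x$ on $(\frac14,1+\delta)$ and $s(x)=x$ elsewhere, where $\delta\ll\eta$. Take $s$ so close to the identity that $(\frac34,1)$ contains a fundamental domain for it.

The maps $sa$ and $s\bar a$ both move every point above $\frac14$ downward. Away from $[\frac14,1]$ by a distance that tends to $0$ with $\delta$, they equal $a$ and $\bar a$, and so are conjugated by $b$. Extend this conjugacy down to $\frac14$ by equivariance, and let it equal $b$ below $\frac14$. This gives a homeomorphism $b'$ with $b'(sa)b'^{-1}=s\bar a$. Since $(sa)^{-1}(s\bar a)=a^{-1}\bar a$, we may replace $(a,b)$ by $(sa,b')$. Make the symmetric change over $T_-$, so that one of its generators moves every point of $(-\eta,\frac34)$ upward.

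The regions $T_-\times[\frac34,1]$ and $T_+\times[0,\frac14]$ are still trivially foliated. On the first, take as holonomy two rationally independent times of a flow that has no fixed point in $(\frac34,1)$. On the second, take a map with an attracting interior fixed point, together with the identity. The second change creates the required curve.

Do this for each product. Every old leaf accumulated on a compact leaf, so every new leaf meets one of the transversals. Using the two maps that move points up and down, we see that it meets the interval $(\frac34,1)$, and it is then dense in that interval. So every minimal set has an interior point, and hence equals $M$. The changes preserve transversality to the interval direction, so the Euler class evaluates to $\chi(\Sigma)\ne0$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The foliation of Lemma \ref{lem:minimalize} satisfies Convention \ref{conv:foliation} with $\Lambda=M$ and any smooth transverse field $Y$. Proposition \ref{prop:skeleton} and Theorem \ref{thm:generic} give a strictly ergodic smooth field homotopic to $Y$. Its normal bundle is isomorphic to the tangent bundle of the foliation.
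\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
\begin{proof}
By Theorem \ref{thm:generic}, it suffices to build a skeleton for an arbitrary smooth nonsingular field $Y$. Inside a small flow box over a disc, choose a flow box $\T\times[-4,4]\times[-6,6]$. It contains the standard spool. Place in it the arc $\ell$ and the spirals
\[
\{(t,y,\pm2^{-t}):-2\le t\le10,\ |y|\le1\}.
\]

Let $\gamma$ be a smooth arc in the annulus $-4\le y\le-1$ that runs along $t=0$ from $y=-1$ to $y=-3$, crosses to $t=\frac12$ within $y\le-3$, and returns along $t=\frac12$ to $y=-1$. Let $\sigma$ be a vertical rectangle over $\gamma$ whose segments are $[-5,5]$ on the first leg and $[\frac32,\frac52]$ on the last. Its top and bottom are two arcs that miss the spool and the spirals. Its final segment lies between the turns $t=-\frac32$ and $t=-\frac12$ of the upper spiral.

Choose finitely many disjoint transverse discs outside the box that meet every forward orbit. Join $\ell$, the spirals, the two arcs and the discs into a tree by further arcs nowhere tangent to $Y$. Near its ends, let each new arc lie in a transverse surface containing the cell to which it is attached. Keep the interiors of the new arcs away from the spool, from $\sigma$, and from the solid region between the first turns of the spirals. This is possible because these sets and the discs do not separate $M$.

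Conditions (S1) and (S2) hold by construction. The rectangle $\sigma$ is a strip, and the corridor between the turns of the upper spiral continues it to a chain ending in $\Gamma$. So the points of the spool over the first leg of $\gamma$ with $y<-1$ drain, which gives (S3).
\end{proof}

\end{document}
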